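\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\Id}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Uniform endpoint estimates]{Uniform endpoint estimates for one-dimensional oscillatory integral operators with smooth phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_\lambda f(x)=\int e^{i\lambda S(x,y)}\chi(x,y)f(y)\,dy$, where $|\p_x^k\p_y^lS|\ge1$. For real analytic $S$, Xiao proved that $T_\lambda$ has norm $O(|\lambda|^{-1/(k+l)})$ on $L^{(k+l)/k}$. We prove this for all smooth phases, with a constant controlled by finitely many derivatives, unless $\{k,l\}$ is $\{1,2\}$ or $\{1,3\}$. For $k=1$ and $l\ge4$ the constant is independent of the phase, which solves a problem of Xiao in that range. For polynomial phases it depends only on the degree, and the two cases above are included. The Newton polygon characterization of $L^p$ decay follows for every smooth phase whose reduced polygon is not one of four quadrants.
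\end{abstract}

\maketitle

\section{Introduction}

If $|u^{(k)}|\ge 1$ on an interval $I$ for some $k\ge2$, van der Corput's lemma \cite{St} gives
\[
\Big|\int_Ie^{i\lambda u(x)}dx\Big|\le C_k|\lambda|^{-1/k}.
\]
The exponent is optimal, and nothing else about $u$ enters the bound. This paper asks how much of this survives for the operator
\[
T_\lambda f(x)=\int_{-\infty}^\infty e^{i\lambda S(x,y)}\chi(x,y)f(y)\,dy .
\]
Here $\chi$ is smooth and supported in $Q=[-1,1]^2$, and $S$ is real and smooth. Write $\|T_\lambda\|_p$ for the norm on $L^p(\mathbb R)$. For integers $k,l\ge1$, the hypothesis and the expected conclusion are
\begin{gather}
|\p_x^k\p_y^lS|\ge1\quad\text{on }Q,\label{hyp}\\
\|T_\lambda\|_{\frac{k+l}k}\le C|\lambda|^{-\frac1{k+l}}.\label{est}
\end{gather}
Xiao \cite{X} proved \eqref{est} for real analytic $S$, with a constant that depends on a resolution of the singularities of $S_{xy}$. That paper raises three questions. Does \eqref{est} hold for smooth phases? Can $C$ be controlled by higher derivatives of $S$? Finally, and this is its Problem, can $C$ be taken independent of $S$? We answer the first two for all pairs outside
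\[
\mathcal E=\{(1,2),(2,1),(1,3),(3,1)\}.
\]

\begin{theorem}\label{smooth}
Let $(k,l)\notin\mathcal E$, and let $S\in C^\infty(Q)$ satisfy \eqref{hyp}. Then \eqref{est} holds, with $C$ depending only on $k,l,\chi$ and an upper bound for $\|S\|_{C^N(Q)}$, where $N=4(k+l)^4$.
\end{theorem}

By a partition of unity, \eqref{est} then holds whenever $\p_x^k\p_y^lS\ne0$ on the support of $\chi$, which is the form used in \cite{X}. When one index equals $1$ and the other is at least $4$, the third question also has a positive answer.

\begin{theorem}\label{uniform}
Let $\min(k,l)=1$ and $\max(k,l)\ge4$. Then \eqref{hyp} implies \eqref{est}, with $C$ depending only on $k,l$ and $\chi$. If $\{k,l\}=\{1,3\}$, the same holds with an additional factor $\log^{5/4}(2+|\lambda|)$.
\end{theorem}

For polynomials the pairs in $\mathcal E$ cause no difficulty.

\begin{theorem}\label{poly}
Let $(k,l)\neq(1,1)$, and let $S$ be a polynomial of degree at most $d$ satisfying \eqref{hyp}. Then \eqref{est} holds with $C$ depending only on $d$ and $\chi$.
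\end{theorem}

We turn to the local statement. The reduced Newton polygon $\mathcal N^*(S)$ is the convex hull of the quadrants $[k,\infty)\times[l,\infty)$ with $k,l\ge1$ and $\p_x^k\p_y^lS(0,0)\ne0$.

\begin{theorem}\label{local}
Let $S$ be smooth, and suppose that $\mathcal N^*(S)$ is not a single quadrant with corner in $\mathcal E$. Let $\chi$ be supported sufficiently close to the origin, with $\chi(0,0)\ne0$. For $\gamma>0$ and $1<p<\infty$,
\[
\|T_\lambda\|_p\lesssim|\lambda|^{-\gamma}\quad\Longleftrightarrow\quad\Big(\frac1{p\gamma},\frac1{p'\gamma}\Big)\in\mathcal N^*(S).
\]
Thus the exponent $\gamma$ is sharp exactly when this point is on the boundary of $\mathcal N^*(S)$.
\end{theorem}

The four excluded quadrants conceal a problem in Fourier restriction theory.

\begin{proposition}\label{obst}
Let $l\ge2$. If the inequality
\begin{equation}\label{max}
\Big\|\sup_{\xi\in\mathbb R^{l-1}}\Big|\int_0^1e^{i(ty^l+\xi_{l-1}y^{l-1}+\dots+\xi_1y)}f(y)\,dy\Big|\,\Big\|_{L^{l+1}(dt)}\lesssim\|f\|_{l+1}
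\end{equation}
fails, then there is a smooth $S$ with $\mathcal N^*(S)=[1,\infty)\times[l,\infty)$ for which \eqref{est}, with $k=1$, fails whenever $\chi(0,0)\ne0$.
\end{proposition}

Hence \eqref{max} is true for $l\ge4$. For $l=2$ it is the endpoint $q=3$ of an instance of the maximal extension conjecture stated by Wu \cite{W}, who proved that conjecture for $q>18/5$; see also \cite{ZZ}. We do not settle the excluded quadrants. The third question also remains open for $k,l\ge2$, for $\{k,l\}=\{1,2\}$, and, as regards the logarithm, for $\{k,l\}=\{1,3\}$.

The case $k=l=1$ of Theorem \ref{smooth} is H\"ormander's theorem \cite{H}, and we do not return to it. The sharp $L^2$ theory is due to Phong and Stein \cite{PS} for analytic phases, and to Rychkov \cite{R} and Greenblatt \cite{G} for smooth ones. It gives \eqref{est} for a fixed smooth phase when $k=l$. For $k\ne l$, Greenleaf and Seeger \cite{GS} treated smooth two-sided folds, and Seeger \cite{Se} obtained almost sharp bounds for the related Radon transforms. Shi and Yan \cite{SY} treated homogeneous polynomials, and Shi, Xu and Yan \cite{SXY} gave a second proof of Xiao's theorem.

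Under \eqref{hyp} alone, with $k=1$ and $l\ge2$, Carbery, Christ and Wright \cite{CCW} obtained the uniform decay $|\lambda|^{-1/(2l)}$ on $L^2$. For $l\ge4$ this follows from Theorem \ref{uniform} by interpolation with the trivial $L^1$ bound. For polynomials, Phong, Stein and Sturm \cite{PSS} proved uniform estimates on more general domains, with a logarithmic loss when $k\ne l$. Shi \cite{Sh} removed the loss for weighted homogeneous polynomials. Under \eqref{hyp}, Theorem \ref{poly} removes it for all polynomials.

Section \ref{strategy} outlines the method and Section \ref{prelim} collects tools. Section \ref{red} reduces the case $k=1$ to an estimate on one interval. Theorems \ref{poly}, \ref{uniform} and \ref{smooth} are proved in Sections \ref{minor}, \ref{major1} and \ref{major2}. The local results are proved in Section \ref{loc}.

\section{Strategy of the proof}\label{strategy}

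Let $k=1$. The difficulty is visible in the model
\[
S(x,y)=xy^l+\xi_{l-1}(x)y^{l-1}+\dots+\xi_1(x)y ,
\]
with arbitrary functions $\xi_j$. A horizontal line may cross the zero set of $S_{xy}$ any number of times, so the usual decomposition by the size of $S_{xy}$ loses its orthogonality.

We use instead the fact that $S(x,\cdot)-S(x',\cdot)$ has at most $l-1$ critical points. The $TT^*$ argument of \cite{CCW} must allow them all to coincide. Two separated intervals, however, have to share them, and this gives a bilinear estimate with the critical exponent $l+1$. For $l\ge4$ we go slightly below that exponent. A form of the broad--narrow decomposition of Bourgain and Guth \cite{BG} produces separated intervals at every scale. (Xu \cite{Xu} has applied their method to degenerate operators in $2+1$ dimensions.) The small gain, combined with orthogonality between scales, lets us add the scales without loss.

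For $k,l\ge2$ we first treat polynomials, using rectangles on which $|S_{xy}|$ is essentially constant, as in \cite{PS,PSS}. The sides of these rectangles form sparse families. A smooth phase is effectively polynomial on squares whose side is a small negative power of $\lambda$. The estimates for $k=1$ let us join these squares along rows and columns. No resolution of singularities is used.

\subsection*{Notation}
We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on the quantities allowed in the statement being proved. Put
\[
P=\p_x\p_yS,\qquad H=\p_x\p_y^lS,\qquad V=\p_x^k\p_yS .
\]
For an interval $\tau$, its concentric dilate is $a\tau$. We set $\mathcal M_rf=(\mathcal M|f|^r)^{1/r}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Functions are extended by zero.

\section{Preliminary: analytic lemmata}\label{prelim}

\begin{lemma}\label{cut}
{\rm(a)} Multiplying a kernel on $I\times J$ by a function $a$ increases its $L^p$ operator norm by at most the factor
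$\|a\|_\infty+|I|\|a_x\|_\infty+|J|\|a_y\|_\infty+|I||J|\|a_{xy}\|_\infty$.

{\rm(b)} If the families $\{X_i\}$ and $\{Y_i\}$ have overlap at most $n$, then
\[
\Big\|\sum_i\Id_{X_i}T_i\Id_{Y_i}\Big\|_p\le n\sup_i\|T_i\|_p.
\]
\end{lemma}

\begin{proof}
For (a), the fundamental theorem of calculus writes $a$ as a superposition of indicators of rectangles. Part (b) is H\"older's inequality.
\end{proof}

By (a) we may replace $\chi$ by $\Id_Q$. Taking adjoints exchanges $k$ and $l$, and conjugation changes the sign of the phase. The estimate \eqref{est} is invariant under translations and separate dilations of $x$ and $y$. So for Theorems \ref{uniform} and \ref{poly} it suffices to bound
\begin{equation}\label{norm}
Tf(x)=\int_0^1e^{iS(x,y)}f(y)\,dy\quad(x\in I_0),\qquad \p_x^k\p_y^lS\ge1\ \text{ on }I_0\times[0,1],
\end{equation}
where $|I_0|\sim|\lambda|^{1/k}$. A bound independent of $I_0$ gives \eqref{est} with any rectangle in place of $Q$, and its indicator in place of $\chi$.

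Let $T_\tau f=T(f\Id_\tau)$. The kernel of $T_\tau T_\tau^*$ is
\[
K_\tau(x,x')=\int_\tau e^{i\phi(y)}dy,\qquad\phi=S(x,\cdot)-S(x',\cdot).
\]
The next lemma takes the place of a factorization. Its proof is the classical extremal argument for Fekete points.

\begin{lemma}\label{roots}
Let $u\in C^n(J)$ be real, with $|u^{(n)}|\ge\Delta$ on the compact interval $J$. There are $z_1,\dots,z_n\in J$ such that
\[
|u(y)|\ge\frac{\Delta}{(n+1)!}\prod_{j=1}^n|y-z_j|\qquad(y\in J).
\]
\end{lemma}

\begin{proof}
Let $w=|u|+\eta$ with $\eta>0$. Choose $z\in J^n$ to maximize the quotient $\prod_{i<j}|z_i-z_j|\big/\prod_jw(z_j)$, and let $y\notin\{z_j\}$. Replacing $z_i$ by $y$ shows that
\[
\frac{w(z_i)}{\prod_{j\ne i}|z_i-z_j|}\le\frac{w(y)}{\prod_{j\ne i}|y-z_j|}.
\]
So each of the $n+1$ terms of the divided difference $u[y,z_1,\dots,z_n]$ has modulus at most $w(y)/\prod_j|y-z_j|$. The divided difference has modulus at least $\Delta/n!$. Now let $\eta\to0$ along a sequence on which $z$ converges.
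\end{proof}

We call the $z_j$ the \emph{nodes} of $u$. If $u$ depends continuously on $x\in I_0$, the admissible pairs $(x,z)$ form a compact set. The lexicographically least choice $z(x)$ is then measurable.

\begin{lemma}\label{vdc}
Suppose that $\phi'$ is monotone on each of $O(1)$ intervals covering the interval $\tau$. Then for $s>0$,
\begin{equation}\label{sub}
\Big|\int_\tau e^{i\phi}\Big|\le|\{y\in\tau:|\phi'(y)|\le s\}|+C/s .
\end{equation}
If $|\phi'(y)|\ge\Delta\prod_{j=1}^{m-1}|y-z_j|$ on $\tau$, the integral is $O(\Delta^{-1/m})$.
\end{lemma}

\begin{proof}
Apply the first derivative test where $|\phi'|>s$. For the second claim take $s=\Delta^{1/m}/2$.
\end{proof}

The monotonicity assumption holds for our $\phi$ if $S$ is a polynomial of bounded degree. It also holds under \eqref{norm} with $k=1$ and $l\ge2$, since then $|\phi^{(l)}|\ge|x-x'|$. In either situation we have the following.

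\begin{lemma}\label{L2}
If $|P|\ge\mu$ on $I\times J$ and $X\subset I$, then
\[
\int_X|T_Jh|^2\lesssim\mu^{-1}\log(1+\mu|X||J|)\,\|h\|_2^2 .
\]
\end{lemma}

\begin{proof}
We have $|\phi'|\ge\mu|x-x'|$, so $|K_J|\lesssim|J|(1+\mu|J||x-x'|)^{-1}$. Apply Schur's test on $X\times X$.
\end{proof}

\section{Reduction to a single interval}\label{red}

Assume \eqref{norm} with $k=1$ and $l\ge2$. Put $p=l+1$ and $r=5/2$, and fix $f\in L^p[0,1]$. For a dyadic interval $\tau\subset[0,1]$ let
\[
m_\tau=\Big(\frac1{|\tau|}\int_{11\tau}|f|^r\Big)^{1/r}.
\]
Then $|T_\tau f|\le|\tau|m_\tau$ and $\|f\Id_\tau\|_2^2\le|\tau|m_\tau^2$.

\begin{proposition}\label{sum}
Let $A\ge1$ and $0<\epsilon\le p-2$. Suppose that measurable sets $E_\tau\subset I_0$ have the following properties.
\begin{enumerate}
\item[(i)] There is a function $y(x)$ with $\dist(y(x),\tau)\le A|\tau|$ whenever $x\in E_\tau$.
\item[(ii)] For $0<\alpha\le1$, the set $X_{\tau,\alpha}=\{x\in E_\tau:|T_\tau f(x)|>\alpha|\tau|m_\tau\}$ satisfies
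\[
\int_{X_{\tau,\alpha}}|T_\tau h|^2\le A\alpha^{2-p+\epsilon}|\tau|^{1-l}\|h\|_2^2\qquad\text{for all }h\in L^2 .
\]
\end{enumerate}
Then $\big\|\sum_\tau\Id_{E_\tau}|T_\tau f|\big\|_p\le C(l,A,\epsilon)\|f\|_p$.
\end{proposition}

\begin{proof}
Taking $h=f\Id_\tau$ in (ii) gives $|X_{\tau,\alpha}||\tau|^l\le A\alpha^{-p}$. Fix dyadic numbers $\alpha\le1$ and $\theta\le A\alpha^{-p}$, and write $X_\tau=X_{\tau,\alpha}$ and $c_\tau=\alpha|\tau|m_\tau$. From now on $\tau$ ranges over the intervals with $\theta<|X_\tau||\tau|^l\le2\theta$. We claim that
\begin{equation}\label{class}
\Big\|\sum_\tau c_\tau\Id_{X_\tau}\Big\|_p^p\lesssim\sum_\tau c_\tau^p|X_\tau|\lesssim\alpha^\epsilon\min(\theta,1)(1+|\log\theta|)\,\|f\|_p^p .
\end{equation}
The $p$-th roots of the right side are summable in $\theta$ and $\alpha$. Since $\Id_{E_\tau}|T_\tau f|\le2\sum_\alpha\alpha|\tau|m_\tau\Id_{X_{\tau,\alpha}}$, the claim suffices. Note that by (i), the sets $X_\tau$ with $|\tau|$ fixed have bounded overlap.

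\emph{Step 1: orthogonality of the scales.} Let $U_\tau=|\tau|^{(l-1)/2}\Id_{X_\tau}T_\tau$, and let $U_jh=(U_\tau h)_{|\tau|=2^{-j}}$, with values in a direct sum of copies of $L^2$. By (ii) and the Cauchy--Schwarz inequality,
\[
\|U_j\|^2\lesssim\Lambda:=\min(\theta,\alpha^{2-p+\epsilon}).
\]
The operator $U_jU_{j+n}^*$ is block diagonal, with one block for each $\tau$ of length $2^{-j}$. This block involves at most $2^n$ intervals $\tau'\subset\tau$ of length $\rho=2^{-n}|\tau|$. Their sets $X_{\tau'}$ have total measure $O(2^n\theta\rho^{-l})$, and $|K_{\tau'}|^2\lesssim\rho|x-x'|^{-1/l}$. So the square of the Hilbert--Schmidt norm of the block is at most a constant times
\[
(|\tau|\rho)^{l-1}\cdot\theta|\tau|^{-l}\cdot\rho\,(2^n\theta\rho^{-l})^{1-1/l}=\theta^{2-1/l}2^{-n/l}.
\]
Thus $\|U_jU_{j'}^*\|\lesssim\min(\Lambda,\theta^{1-1/(2l)}2^{-|j-j'|/(2l)})$. Since $\Lambda\ge\min(\theta,1)$, Schur's test for this matrix of operators gives
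\begin{equation}\label{bessel}
\sum_\tau\|U_\tau h\|_2^2\lesssim\Lambda'\|h\|_2^2,\qquad\Lambda'=\Lambda(1+|\log\theta|).
\end{equation}

\emph{Step 2: the second inequality in \eqref{class}.} For $a\in\mathbb Z$, let $\Omega_a$ be the union of the $\tau$ with $2^a<m_\tau\le2^{a+1}$. We have $\mathcal M_rf\gtrsim2^a$ on $\Omega_a$. Also $\|U_\tau f\|_2^2\ge\alpha^2|\tau|^pm_\tau^2|X_\tau|$. Applying \eqref{bessel} to each $f\Id_{\Omega_a}$, we get
\[
\sum_\tau c_\tau^p|X_\tau|\lesssim\alpha^{p-2}\Lambda'\sum_a2^{a(p-2)}\int_{\Omega_a}|f|^2\lesssim\alpha^{p-2}\Lambda'\int(\mathcal M_rf)^{p-2}|f|^2 .
\]
The last integral is $O(\|f\|_p^p)$ because $r<p$. Finally $\alpha^{p-2}\Lambda\le\alpha^\epsilon\min(\theta,1)$.

\emph{Step 3: the first inequality.} Let $F_j=\sum_{|\tau|=2^{-j}}c_\tau\Id_{X_\tau}$ and $D_j=\{F_j>0\}$. If $|\tau'|=2^{-j-n}$ with $n\ge0$, then by (i) the set $X_{\tau'}$ meets only $O(1)$ sets $X_\tau$ with $|\tau|=2^{-j}$. Hence
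\[
|X_{\tau'}\cap D_j|\lesssim\theta2^{jl}\lesssim2^{-nl}|X_{\tau'}|.
\]
Let $j(x)$ be the least $j$ with $x\in D_j$. On $\bigcup D_j$ we have $\sum_jF_j(x)=\sum_{n\ge0}F_{j(x)+n}(x)$, and
\[
\int F_{j(x)+n}(x)^p\,dx\le\sum_j\int_{D_j}F_{j+n}^p\lesssim2^{-nl}\sum_\tau c_\tau^p|X_\tau| .
\]
Take $p$-th roots and sum in $n$.
\end{proof}

\section{The minor case: polynomial phases}\label{minor}

We prove Theorem \ref{poly} in the form \eqref{norm}. We use a standard consequence of the Tarski--Seidenberg theorem \cite{BCR}. A subset of $\mathbb R$ defined by a fixed first-order formula in polynomial inequalities is a union of $O(1)$ intervals and points, uniformly in the coefficients.

\subsection{Case 1: $k=1$ and $l\geq2$}
Call $S$ \emph{$A$-tame} if, for every dyadic $\tau$, the set
\[
G_\tau=\{x\in I_0:|P(x,y)|\ge A|\tau|^{l-1}\text{ for all }y\in\tau\}
\]
is covered by at most $A$ intervals $I$ such that $|P|\ge|\tau|^{l-1}$ on $I\times\tau$. A polynomial of degree $d$ is $A$-tame for some $A=A(d)$: use the components of $G_\tau$. So the next lemma settles this case.

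\begin{lemma}\label{tame}
If a smooth phase as in Section \ref{red} is $A$-tame, then $\|T\|_{l+1}\le C(l,A)$.
\end{lemma}

\begin{proof}
Let $z_1(x),\dots,z_{l-1}(x)$ be the nodes of $P(x,\cdot)$. If they are all at distance at least $C|\tau|$ from $\tau$, then $x\in G_\tau$. So for each $x$, the maximal dyadic $\tau$ with $x\in G_\tau$ tile $[0,1]$ up to a finite set. Each of them is within $C'|\tau|$ of a node.

For fixed $j$, let $E_\tau$ be the set of $x$ for which $\tau$ is maximal and within $C'|\tau|$ of $z_j(x)$. It suffices to apply Proposition \ref{sum} for each $j$, and (i) is clear. With $\theta=|X_{\tau,\alpha}||\tau|^l$, Lemma \ref{L2} gives
\[
\int_{X_{\tau,\alpha}}|T_\tau h|^2\lesssim\log(1+\theta)\,|\tau|^{1-l}\|h\|_2^2 .
\]
Taking $h=f\Id_\tau$ yields $\alpha^2\theta\lesssim\log(1+\theta)\le\theta^{1/2}$. Hence $\log(1+\theta)\lesssim\alpha^{-1/2}$, and (ii) holds with $\epsilon=1/2$.
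\end{proof}

\subsection{Case 2: $k,l\ge2$}
Put $q=k+l$ and $p=q/k$. Discard the finitely many $x$ with $P(x,\cdot)\equiv0$. For every other $x$, select the maximal dyadic $J\subset[0,1]$ such that $P(x,\cdot)$ has no complex zero within distance $|J|$ of $J$. There are $O(1)$ of each length. On each of them $|P(x,y)|\sim|P(x,c_J)|$, where $c_J$ is the centre.

For given $J$ and dyadic $\mu$, the $x$ which select $J$ and satisfy $\mu\le|P(x,c_J)|<2\mu$ form $O(1)$ intervals $I$. We obtain a tiling, up to a null set, by rectangles $R=I\times J$ on which $|P|\sim\mu$. Set
\[
\Theta_R=\mu|I||J|,\qquad\kappa_R=\mu|I|^{1-k}|J|^{1-l}.
\]
Markov's inequality for polynomials and \eqref{norm} give
\begin{equation}\label{markov}
\kappa_R\gtrsim1,\qquad|H|\lesssim\kappa_R|I|^{k-1},\qquad|V|\lesssim\kappa_R|J|^{l-1}\quad\text{on }R .
\end{equation}

Define $s$ by $s'=2q/3$, so that $s<\min(p,p')\le2$. Interpolate Lemma \ref{L2} with the trivial $L^1\to L^\infty$ bound, and use $|I||J|=(\Theta_R/\kappa_R)^{1/q}|I|^{1/p'}|J|^{1/p}$. The contribution of $R$ to $\langle Tf,g\rangle$ is then at most a constant times
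\begin{equation}\label{piece}
\Big(\frac{\Theta_R}{\kappa_R}\Big)^{\frac1q}\Big(\frac{\log(1+\Theta_R)}{\Theta_R}\Big)^{\frac3{2q}}\Big(|J|^{\frac1p}\inf_J\mathcal M_sf\Big)\Big(|I|^{\frac1{p'}}\inf_I\mathcal M_sg\Big).
\end{equation}
Fix dyadic $\Theta,\kappa$, and consider the rectangles with $\Theta_R\in[\Theta,2\Theta)$ and $\kappa_R\in[\kappa,2\kappa)$.

\begin{lemma}\label{sparse}
For these rectangles there are sets $J_R^\circ\subset J$ and $I_R^\circ\subset I$, of at least half the measure, such that both families have overlap $O(\log(2+\kappa))$.
\end{lemma}

\begin{proof}
In this class $|I|^k|J|^l\sim\Theta/\kappa$, so either side length determines the other, and $\mu$, up to constants. Thus for a given $|J|$, the sides $J$ have bounded overlap, and so do the sides $I$. The rest of the argument is symmetric in $x$ and $y$, and we treat $J$.

Pick $x_R\in I$. Let $J_R^\circ$ consist of the $y\in J$ at distance at least $|J|/(4l)$ from the $l-1$ nodes of $V(x_R,\cdot)$. Then $|J_R^\circ|\ge|J|/2$, and $|V(x_R,y)|\gtrsim|J|^{l-1}$ on $J_R^\circ$.

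Fix $y$. If $y\in J_R^\circ$, then \eqref{markov} places $x_R$ within $O(\kappa|I|)$ of one of the $k-1$ nodes of $H(\cdot,y)$. Suppose that two such rectangles $R$ and $R'=I'\times J'$ share this node, with $|J'|\le|J|$. Then $|I|\lesssim|I'|$, so $|x_R-x_{R'}|\lesssim\kappa|I'|$. Since $V(\cdot,y)$ has degree at most $d$,
\[
|J|^{l-1}\lesssim|V(x_R,y)|\lesssim\kappa^d\sup_{I'}|V(\cdot,y)|\lesssim\kappa^{d+1}|J'|^{l-1}.
\]
So only $O(\log(2+\kappa))$ lengths occur for each node.
\end{proof}

By the lemma, H\"older's inequality and the maximal theorem, the sum of \eqref{piece} over the class is at most a constant times
\[
\kappa^{-1/q}\log(2+\kappa)\;\Theta^{1/q}\big(\Theta^{-1}\log(1+\Theta)\big)^{3/(2q)}\|f\|_p\|g\|_{p'} .
\]
This is summable over dyadic $\Theta>0$ and $\kappa\gtrsim1$. Theorem \ref{poly} follows.

\section{The first major case: $k=1$}\label{major1}

Here $\p_x\p_y^lS\ge1$ on a rectangle, and no upper bounds are assumed. We write $\Delta=|x-x'|$. Until Lemma \ref{off}, $l\ge3$, $p=l+1$ and $r=5/2$.

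\subsection{Separated intervals}
Let $n\in\{2,3\}$ and $\delta\le1$. Let $\tau_1,\dots,\tau_n$ be intervals of length at most $1$, at mutual distance at least $\delta$. The function $\phi'$ has $l-1$ nodes. Let $n_i-1$ of them be at distance less than $\delta/2$ from $\tau_i$. Lemmas \ref{roots} and \ref{vdc} give
\begin{equation}\label{share}
|K_{\tau_i}(x,x')|\lesssim\delta^{-l}(1+\Delta)^{-1/n_i},\qquad\sum_in_i\le l-1+n .
\end{equation}
The integers $n_i$ depend on $(x,x')$, but always $\sum1/n_i\ge n^2/(l-1+n)$.

The product $\prod T_{\tau_i}f_i$ is the image of $f_1\otimes\dots\otimes f_n$ under a linear operator $\mathbf T$ on $L^2(\prod\tau_i)$, and $\mathbf T\mathbf T^*$ has kernel $\prod K_{\tau_i}$. By the Hardy--Littlewood--Sobolev inequality,
\begin{equation}\label{multi}
\Big\|\prod_{i=1}^nT_{\tau_i}f_i\Big\|_s\lesssim\delta^{-C}\prod_{i=1}^n\|f_i\|_2\qquad\text{if } s>2\text{ and }s\ge\frac{2(l-1+n)}{n^2}.
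\end{equation}
For $n=2$ and $l\ge4$ we may take $s=p/2$. This gives the next lemma with $\epsilon=0$; we need a little more.

\begin{lemma}\label{gain}
Let $l\ge4$. Let $\tau,\tau'$ be unit intervals with $1\le\dist(\tau,\tau')\le4$, and let $\|f\|_{L^r(\tau\cup\tau')}\le1$. There is $\epsilon=\epsilon(l)\in(0,1)$ such that for $0<\alpha\le1$ the set
\[
X=\{x:|T_\tau f(x)|>\alpha,\ |T_{\tau'}f(x)|>\alpha\}
\]
has measure $O(\alpha^{-p+\epsilon})$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is small. If $\sigma\subset\tau$ and $|T_\sigma f\,T_{\tau'}f|\ge\alpha^2/2$ on a set $Y$, then duality for $\mathbf T$ gives
\begin{equation}\label{gram}
\alpha^4|Y|^2\le4\iint_{Y\times Y}|K_\sigma K_{\tau'}| .
\end{equation}

\emph{The case $l=4$.} Positive integers with $n_1+n_2\le5$ satisfy $1/n_1+1/n_2\ge5/6$. By \eqref{share} and \eqref{gram}, $\alpha^4|X|\lesssim|X|^{1/6}$. So $|X|\lesssim\alpha^{-24/5}$, and $24/5<p$.

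\emph{A reduction for $l\ge5$.} Cut $\tau$ into intervals $\omega$ of length $\delta$, where $1/\delta$ is an integer. H\"older's inequality gives $\|f\Id_\omega\|_2\le\delta^{1/10}$. Apply \eqref{multi} to $\omega$ and $\tau'$, which are at distance at least $1$. The part of $X$ where $|T_\omega f|>\alpha/10$ for some $\omega$ has measure at most
\[
C\alpha^{-p}\sum_\omega\|f\Id_\omega\|_2^{p/2}\lesssim\alpha^{-p}\delta^{(p-4)/20}.
\]
Let $X'$ be the rest of $X$. Then
\begin{equation}\label{spread}
|T_{\tau\setminus3\omega}f|\ge\alpha/2\quad\text{on }X',\text{ for every }\omega .
\end{equation}
It suffices to prove $|X'|\lesssim\delta^{-C}\alpha^{-b}$ for some $b<p$, since we can then take $\delta$ comparable to a small power of $\alpha$.

\emph{The case $l\ge6$.} For $x\in X'$ there is $\omega_1$ with $|T_{\omega_1}f(x)|\ge\alpha\delta$. By \eqref{spread} there is $\omega_2$ outside $3\omega_1$ with $|T_{\omega_2}f(x)|\ge\alpha\delta/2$. Since $l\ge6$, we can choose $s$ with $\max(2,2(l+2)/9)<s<p/3$. Applying \eqref{multi} to each triple $\omega_1,\omega_2,\tau'$ gives $|X'|\lesssim\delta^{-C}\alpha^{-3s}$.

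\emph{The case $l=5$.} Now $|K_\tau K_{\tau'}|\lesssim\Delta^{-2/3}$. In \eqref{gram} with $Y=X'$ and $\sigma=\tau$, the pairs with $|K_\tau K_{\tau'}|<\alpha^4/8$ can be absorbed into the left side. Hence there is $x_0$ such that
\[
\alpha^4|X'|\lesssim\alpha^{-11/6}+|W|^{1/3},
\]
where
\[
W=\{x\in X':|x-x_0|\ge\alpha^{-11/2},\ |K_\tau K_{\tau'}|(x,x_0)\ge\alpha^4/8\}.
\]
We show that $|W|\lesssim\delta^{-C}\alpha^{-11/2}$, which gives $b=35/6<6$. We treat the points $x>x_0$. For the others, change the sign of the function $v_x$ below.

Let $x\in W$. Unless $n_1=n_2=3$ in \eqref{share}, we have $1/n_1+1/n_2\ge3/4$, so $|K_\tau K_{\tau'}|\lesssim\alpha^{33/8}$. This is impossible for small $\alpha$. Thus both kernels are $O(\alpha^{11/6})$ at $(x,x_0)$, and hence both have modulus $\gtrsim\beta:=\alpha^{13/6}$.

Put $v_x=\p_yS(x,\cdot)-\p_yS(x_0,\cdot)$. By \eqref{sub} and piecewise monotonicity, $|v_x|\lesssim1/\beta$ on intervals $[a_1,a_2]\subset\tau$ and $[a_3,a_4]\subset\tau'$ of length $\sim\beta$. The cubic $L$ that interpolates $v_x$ at the $a_i$ is $O(\beta^{-2})$ on $\tau$. Moreover
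\[
v_x(y)=L(y)+\frac{v_x^{(4)}(\zeta)}{24}\prod_{i=1}^4(y-a_i)
\]
for some $\zeta=\zeta(y)$, and $v_x^{(4)}>0$. The product is nonnegative on $\tau\setminus[a_1,a_2]$. Therefore
\[
v_x\ge-C_1\beta^{-2}\ \text{ on }\tau,\qquad\min_\tau v_x\le C_1\beta^{-2}.
\]

Fix $\omega$, and let $Y$ be the set of these $x$ for which $\min_\omega v_x\le C_1\beta^{-2}$. For $x,x'\in Y$, the function $\phi'=v_x-v_{x'}$ is at most $2C_1\beta^{-2}$ at one point of $\omega$ and at least $-2C_1\beta^{-2}$ at another. By continuity, $|\phi'|\le2C_1\beta^{-2}$ somewhere in $\omega$.

If $\Delta\ge\Delta_0:=C\delta^{-4}\beta^{-2}$, this forces one of the four nodes of $\phi'$ to lie within $\delta/2$ of $\omega$. That node is at distance at least $\delta/2$ from both $\sigma=\tau\setminus3\omega$ and $\tau'$. Only three nodes remain, so $|K_\sigma K_{\tau'}|\lesssim\delta^{-C}\Delta^{-5/6}$, as in the case $l=4$. For $\Delta<\Delta_0$ we use the bound $O(\Delta^{-2/3})$. By \eqref{spread} and \eqref{gram},
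\[
\alpha^4|Y|\lesssim\Delta_0^{1/3}+\delta^{-C}|Y|^{1/6}.
\]
Hence $|Y|\lesssim\delta^{-C}(\alpha^{-49/9}+\alpha^{-24/5})\lesssim\delta^{-C}\alpha^{-11/2}$. Summing over $\omega$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
Assume \eqref{norm}, and fix $f$ and $x$. We construct closed intervals $[0,1]=W_0\supset W_1\supset\cdots$, where $W_j$ consists of at most three dyadic intervals of length $2^{-j}$. Among the dyadic intervals of length $2^{-j-1}$ in $W_j$, let $\tau'$ be the leftmost one that maximizes $|T_{\tau'}f(x)|$. Put $W_{j+1}=W_j\cap3\tau'$, and \emph{discard} the other intervals of length $2^{-j-1}$ in $W_j$.

The $W_j$ shrink to a point $y(x)$, and the discarded intervals tile $[0,1]$ up to a null set. Let $E_\tau$ be the set of $x$ for which $\tau$ is discarded. Then
\begin{equation}\label{bn}
|Tf|\le\sum_jB_j,\qquad B_j=\sum_{|\tau|=2^{-j}}\Id_{E_\tau}|T_\tau f| .
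\end{equation}
Condition (i) of Proposition \ref{sum} holds with $A=6$. Moreover, for $x\in E_\tau$,
\begin{equation}\label{partner}
|T_\tau f(x)|\le|T_{\tau'}f(x)|
\end{equation}
for one of the $O(1)$ dyadic $\tau'$ with $|\tau'|=|\tau|\le\dist(\tau,\tau')\le4|\tau|$.

Let $l\ge4$. The substitution $y=c+|\tau|y'$, $x=|\tau|^{-l}x'$ preserves the hypothesis on $S$ and the form of (ii). So in checking (ii) we may assume $|\tau|=m_\tau=1$. By \eqref{partner}, $X_{\tau,\alpha}$ is covered by $O(1)$ sets $X$ as in Lemma \ref{gain}. For each of them, H\"older's inequality and \eqref{multi} give
\[
\int_X|T_\tau h|^2\le\alpha^{-2}|X|^{1-4/p}\|T_\tau h\,T_{\tau'}f\|_{p/2}^2\lesssim\alpha^{2-p+\epsilon(1-4/p)}\|h\|_2^2 .
\]
As $p>4$, this is (ii). Proposition \ref{sum} now gives $\|T\|_p\lesssim1$.

Let $l=3$, and put $\ell=\log(2+|I_0|)$. After the same substitution $|K_\tau K_{\tau'}|\lesssim(1+\Delta)^{-1}$. By Schur's test, \eqref{multi} holds for $n=s=2$ with an extra factor $\ell^{1/2}$. Using \eqref{partner}, scaling back and summing over $\tau$, we get $\|B_j\|_4\lesssim\ell^{1/4}\|f\|_4$. Trivially also $\|B_j\|_4\lesssim|I_0|^{1/4}2^{-3j/4}\|f\|_4$. Summing in $j$ gives $\|T\|_4\lesssim\ell^{5/4}$. \qed

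\subsection{An off-diagonal estimate}

\begin{lemma}\label{off}
Let $l\ge2$, $l+2\le q<\infty$ and $1/p+l/q=1$. If $|\p_x\p_y^lS|\ge\lambda>0$ on a rectangle, then the operator with kernel $e^{iS}$ on that rectangle maps $L^p$ to the Lorentz space $L^{q,p}$ with norm at most $C(l,q)\lambda^{-1/q}$.
\end{lemma}

\begin{proof}
By scaling we may assume \eqref{norm} with $k=1$. If $l=2$, the kernel of $TT^*$ is $O(\Delta^{-1/2})$. It maps $L^{4/3,2}$ to $L^{4,2}$ by O'Neil's convolution inequality \cite{O}. So $T:L^2\to L^{4,2}$, which is the claim for $q=4$.

If $l\ge3$, put $b=l+3/2$ and $1/a_0=1-l/b$. Then $2<a_0<b$. For $2\le a\le b$, \eqref{partner} and the rescaled form of \eqref{multi} with $s=b/2$ give
\[
\|\Id_{E_\tau}T_\tau f\|_b\lesssim|\tau|^{1/a_0-1/a}\|f\|_{L^a(11\tau)}.
\]
Hence for $|f|\le\Id_F$ we have $\|B_j\|_b\lesssim|F|^{1/a_0}(2^j|F|)^{1/a-1/a_0}$. Take $a=2$ if $2^j|F|\le1$ and $a=b$ otherwise, as in Bourgain's summation argument \cite{B}. By \eqref{bn}, $\|Tf\|_b\lesssim|F|^{1/a_0}$.

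In both cases, real interpolation with the bound $L^1\to L^\infty$ gives the remaining values of $q$.
\end{proof}

\section{The second major case: $k,l\ge2$}\label{major2}

We complete the proof of Theorem \ref{smooth}. Put $q=k+l$ and $p=q/k$. We may assume that $\lambda$ is large and positive. For $\Omega\subset Q$, let $T[\Omega]$ be the operator with kernel $e^{i\lambda S}\Id_\Omega$. Choose $\delta\sim\lambda^{-1/(3q^3)}$ with $1/\delta$ an integer, and let $\delta'=\delta^q$.

\subsection{Small rectangles}
Let $R$ have diameter $O(\delta^{1/q})$, and let $S_0$ be the Taylor polynomial of $S$ of degree $N-1$ at a point of $R$. Since $N-q\ge3q^4$, all derivatives of $S-S_0$ of order at most $q$ are $O(1/\lambda)$ on $R$. By Lemma \ref{cut}(a) we may replace $S$ by $S_0$, and Theorem \ref{poly} gives
\begin{equation}\label{small}
\|T[R]\|_p\lesssim\lambda^{-1/q}.
\end{equation}
Suppose in addition that $|H|,|V|\ge\delta'$ on $R$. Then Theorem \ref{poly} also applies with the pairs $(1,l)$ and $(k,1)$. The exponent $p$ lies between $(k+1)/k$ and $l+1$, and both $k+1$ and $l+1$ are at most $q-1$. Interpolation gives
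\begin{equation}\label{better}
\|T[R]\|_p\lesssim(\lambda\delta')^{-1/(q-1)}.
\end{equation}

\subsection{Rows and columns}
We claim that
\begin{equation}\label{row}
\|T[[-1,1]\times J]\|_p\lesssim\lambda^{-1/q}\qquad\text{if }|J|=\delta .
\end{equation}
Fix $c\in J$, and let $Z$ be the set of nodes of $H(\cdot,c)$. For $y\in J$ we have $H(x,y)=H(x,c)+O(\delta)$. Therefore
\[
|H(x,y)|\gtrsim\dist(x,Z)^{k-1}\qquad\text{if }\dist(x,Z)\ge C\delta^{1/(k-1)}.
\]
The other $x$ contribute $O(1)$ rectangles, to which \eqref{small} applies. What remains splits into $O(1)$ intervals, on each of which $\dist(x,Z)=|x-z|>0$ for a fixed $z$.

On such an interval substitute $t=|x-z|^k$, in the spirit of the lifting argument of \cite{SY,X}. Then $|\p_t\p_y^lS|\gtrsim1$. Let $F(t)$ be the output of the operator in this variable, and $F^*$ its decreasing rearrangement. Since $p/q=1/k$, Lemma \ref{off} gives
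\[
\int|F|^p\,dx=\frac1k\int|F(t)|^pt^{\frac1k-1}dt\le\int_0^\infty F^*(t)^pt^{\frac pq-1}dt\lesssim\lambda^{-p/q}\|f\|_p^p .
\]
This proves \eqref{row}. By taking adjoints, the same bound holds for columns $I\times[-1,1]$ with $|I|=\delta$.

\subsection{Summation}
Let $I$ and $J$ range over the partition of $[-1,1]$ into intervals of length $\delta$. Let $I'$ and $J'$ range over its refinement into intervals of length $\delta'$. Let $X_J$ be the union of the $I'$ such that $|V|\le\delta'$ somewhere on $I'\times J$. Let $Y_I$ be the union of the $J'$ such that $|H|\le\delta'$ somewhere on $I\times J'$.

If $x\in X_J$, then $|V(x,y)|\lesssim\delta'$ for some $y\in J$. So $J$ is within $O(\delta)$ of a node of $V(x,\cdot)$. Thus the $X_J$ have bounded overlap, and likewise the $Y_I$. Put
\[
\Omega_1=\bigcup_JX_J\times J,\qquad\Omega_2=\bigcup_II\times Y_I .
\]
Then $\Omega_1\cap\Omega_2=\bigcup_{I,J}(X_J\cap I)\times(J\cap Y_I)$. In each of these three unions, both families of factors have bounded overlap. By Lemma \ref{cut}(b), the row and column bounds, and \eqref{small}, the three operators have norm $O(\lambda^{-1/q})$. By inclusion and exclusion, so does $T[\Omega_1\cup\Omega_2]$.

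The rest of $Q$ consists of $O(\delta'^{-2})$ squares $I'\times J'$ to which \eqref{better} applies. Together they contribute at most a constant times
\[
\delta'^{-3}\lambda^{-1/(q-1)}\sim\lambda^{1/q^2-1/(q-1)}\le\lambda^{-1/q}.
\]
Theorem \ref{smooth} is proved.

\section{The local estimates}\label{loc}

\subsection{Sufficiency in Theorem \ref{local}}
By interpolation, using also the trivial bounds on $L^1$ and $L^\infty$, it suffices to prove \eqref{est} at each vertex of $\mathcal N^*(S)$. Theorem \ref{smooth} covers the vertices outside $\mathcal E$. By symmetry we are left with a vertex $(1,l)$, $l\in\{2,3\}$, that is not the only vertex.

\emph{Case 1: $\p_x^nP(0,0)\ne0$ for some $n$.} On a small square, $P(\cdot,y)$ takes each value at most $n$ times. After the normalization \eqref{norm} we have $1\le\p_y^{l-1}P\le M$, with $M$ independent of $\lambda$. Let $\tau=[a,b]$. Since $l\le3$, the function $P(x,\cdot)$ differs on $\tau$ from its linear interpolant at $a,b$ by at most $M|\tau|^{l-1}$. The set $G_\tau$ is covered by the two sets
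\[
\{x:\pm P(x,a)\ge A|\tau|^{l-1}\ \text{ and }\ \pm P(x,b)\ge A|\tau|^{l-1}\}.
\]
These consist of $O(n)$ intervals $I$, and $|P|\ge(A-M)|\tau|^{l-1}$ on each $I\times\tau$. So $S$ is $A$-tame for large $A$, and Lemma \ref{tame} applies.

\emph{Case 2: $P(\cdot,0)$ is flat at $0$.} Then the vertices are $(1,3)$ and $(m+1,2)$ for some $m\ge1$. We treat each quadrant of the plane separately. After a dilation $(x,y)\mapsto(\pm cx,\pm c^my)$ with $c$ small, and multiplication of $S$ by a constant, Taylor's theorem gives on $[0,1]^2$
\[
P=y^2+bx^my+e,\qquad|e|\le\eta(y^2+x^{2m}),\qquad|e_y|\le\eta(y+x^m),\qquad P_{yy}\ge1 .
\]
Here $b\ne0$ is fixed and $\eta$ is as small as we wish. Choose $C_0=C_0(b)$ so that $P\ge y^2/2$ when $y\ge C_0x^m$.

For $\tau=[2^{-j},2^{1-j}]$ with $j\ge1$, let $E_\tau=\{x:C_0x^m\le2^{-j}\}$. Let $E_\tau$ be empty for all other $\tau$. Then $P\ge|\tau|^2/2$ on the rectangle $E_\tau\times\tau$. Once $\lambda$ is scaled into $x$, condition (i) of Proposition \ref{sum} holds with $y(x)=0$, and (ii) holds as in Lemma \ref{tame}. So these rectangles together contribute $O(\lambda^{-1/4})$ on $L^4$.

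What remains is the union of the rectangles $I_j\times J_j$, $j\ge-C$, where
\[
I_j=\{x\in[0,1]:2^{-j-1}<C_0x^m\le2^{-j}\},\qquad J_j=[0,\min(1,2^{-j})].
\]
For $x,x'\in I_j$, let $\phi=\lambda(S(x,\cdot)-S(x',\cdot))$ and $D=\lambda|x-x'|2^{-j}$. Up to the error from $e$, we have $\phi'=\lambda(x-x')(y^2+uy)$ with $|u|\sim2^{-j}$. For small $\eta$ it follows that $2^j|\phi'|+|\phi''|\gtrsim D$ on $J_j$. Since $\phi''$ is monotone, the first and second derivative tests give
\[
\Big|\int_{J_j}e^{i\phi}\Big|\lesssim D^{-1/2}+\min(2^{-j},2^j/D)\lesssim D^{-1/2}.
\]
By $TT^*$ and the Hardy--Littlewood--Sobolev inequality, followed by Hardy's inequality,
\[
\sum_j\|T[I_j\times J_j]f\|_4^4\lesssim\lambda^{-1}\sum_j2^j\Big(\int_0^{2^{-j}}|f|^2\Big)^2\lesssim\lambda^{-1}\|f\|_4^4 .
\]
The $I_j$ are disjoint, so this proves sufficiency.

We remark that the excluded quadrants are harmless for analytic $S$. If the polygon is $[1,\infty)\times[l,\infty)$, then $P=y^{l-1}U$ with $U(0,0)\ne0$. Such a phase is tame near the origin, with $I=I_0$. So the theorem of \cite{X} is recovered in full.

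\subsection{Necessity in Theorem \ref{local}}
We use the usual example, as in \cite{X}. If $(\frac1{p\gamma},\frac1{p'\gamma})\notin\mathcal N^*(S)$, there are $w_1,w_2>0$ such that $w_1/p+w_2/p'<\gamma$, while $w_1a+w_2b\ge1$ for all $(a,b)\in\mathcal N^*(S)$. On the box $|x|\le c\lambda^{-w_1}$, $|y|\le c\lambda^{-w_2}$, Taylor's theorem gives $|P|\lesssim\lambda^{w_1+w_2-1}$. Hence
\[
\lambda\,|S(x,y)-S(x,0)-S(0,y)+S(0,0)|\lesssim c^2 .
\]
Take $c$ small and test on $f(y)=e^{-i\lambda S(0,y)}\Id_{|y|\le c\lambda^{-w_2}}$. This gives $\|T_\lambda\|_p\gtrsim\lambda^{-w_1/p-w_2/p'}$, which is not $O(\lambda^{-\gamma})$. \qed

\subsection{Proof of Proposition \ref{obst}}
Let $p=l+1$ and suppose that \eqref{max} fails. Linearize the supremum, approximate the linearizing function by a smooth one, and translate in $t$ by modulating $f$. For each $n$ we obtain $f_n$ with $\|f_n\|_p=1$, a number $L_n\ge1$, and functions $\xi_{n,j}\in C_0^\infty((L_n,2L_n))$ such that
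\[
\int_{L_n}^{2L_n}\Big|\int_0^1e^{i(ty^l+\sum_j\xi_{n,j}(t)y^j)}f_n(y)\,dy\Big|^pdt\ge n .
\]
Put $\Lambda_n=2^nL_n$ and
\[
S(x,y)=xy^l+\sum_{n\ge1}\Lambda_n^{-1}\sum_{j=1}^{l-1}\varepsilon_n^{l-j}\xi_{n,j}(\Lambda_nx)y^j .
\]
The $n$-th term is supported in $2^{-n}<x<2^{1-n}$. If $\varepsilon_n\to0$ fast enough, then $S$ is smooth and its Taylor series at the origin is $xy^l$.

Let $\lambda_n=\Lambda_n\varepsilon_n^{-l}$. For $t\in[L_n,2L_n]$, the function $\lambda_nS(t/\Lambda_n,\varepsilon_ny)$ is the phase displayed above. Remove $\chi$ near the origin by Lemma \ref{cut}(a), and test on $f_n(\cdot/\varepsilon_n)$. For large $n$ this gives
\[
\|T_{\lambda_n}\|_p^p\gtrsim n\Lambda_n^{-1}\varepsilon_n^{l}=n/\lambda_n ,
\]
so \eqref{est} fails. \qed

\end{document}
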